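\documentclass[leqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ad}{\mathrm{ad}E}
\newcommand{\End}{\mathrm{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Trapping instantons]{Trapping instantons: a counterexample to the Atiyah--Jones conjecture for Riemannian four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

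\subjclass[2020]{Primary 58D27; Secondary 53C07}
\keywords{Yang--Mills gauge theory, gluing ASD connections, Atiyah--Jones conjecture, obstruction space}

\begin{abstract}
The Atiyah--Jones conjecture for a closed Riemannian four-manifold predicts that the moduli space of instantons of large charge has the low-degree topology of the space of all connections. In particular it should be connected. We show that this is false in general. We construct a smooth metric on a closed simply connected four-manifold such that, for every large $k$, the moduli space of $SU(2)$ instantons of charge $k$ has spheres among its connected components. The number of these spheres can grow as fast as we like. The metric is obtained by gluing infinitely many instantons, one after another, along a line on which an obstruction form vanishes.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in Yang--Mills theory asks what the space of solutions looks like when the number of instantons is not bounded. Tsukamoto [Ts] studied it on infinite connected sums, where he glued infinitely many instantons and found an infinite dimensional space of parameters. On a closed Riemannian 4-manifold $(X,g)$ the question concerns the moduli spaces $M_k(X,g)$ of instantons of charge $k$ as $k\to\infty$, and it has an expected answer. The inclusion of $M_k(X,g)$ into the space of all irreducible connections modulo gauge should induce isomorphisms of homology and homotopy groups in a range of degrees which grows with $k$. This is the Atiyah--Jones conjecture. It was stated in [AJ] for framed connections on the round 4-sphere; for the general formulation see the introduction of [Ga].

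There is a good deal of evidence for it. Taubes proved that the moduli spaces of $S^4$ are connected [T2], and that on \emph{every} closed Riemannian 4-manifold the conjecture holds after passing to the limit under the maps which glue in further instantons [T3]. The conjecture for $S^4$ is a theorem of Boyer, Hurtubise, Mann and Milgram [BHMM]. Ruled and rational surfaces are treated in [HM] and [Ga]. On any projective surface with a Hodge metric the moduli spaces are connected for large $k$, by Gieseker--Li [GL] and O'Grady [O].

We show that the conjecture is false for general Riemannian metrics, already in degree zero. For one fixed smooth metric, $M_k(X,g)$ has compact components for all large $k$, and the number of them exceeds any prescribed function of $k$. Thus the passage to the limit in Taubes' theorem is necessary, and the theorem of Gieseker--Li and O'Grady has no Riemannian analogue.

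A compact component is born when the quadratic part of the Kuranishi map at an obstructed solution is definite. For large $k$ this looks impossible. A small instanton feels an obstruction form through a harmonic function of its parameters, and such a function has no minimum. We get around this by placing the instantons on a line along which the obstruction form vanishes to high order. The short range interaction between them then cancels. What remains can be made positive by changing the metric, and the changes needed become smaller in higher and higher $C^n$ norms. This is the main point of the paper.

The general tools are not new. Gluing with obstructions is due to Taubes [T1] and Donaldson [D2], and the removal of obstructions by varying the metric to Freed and Uhlenbeck [FU]. Our manifold is a connected sum with acyclic summands, the building blocks used in [Ts]. Their gluing parameters serve here to cancel all obstructions but one.

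Section 2 states the theorem and introduces the objects which we carry through an induction. Section 3 contains the estimates for perturbations of the metric. The gluing construction is in Section 4, and the starting point of the induction in Section 5. We complete the proof in Section 6.

\section{Main Results}

\subsection{Review of the deformation theory}\label{sub:review}
Our references are [DK] and [FU]. Let $(X,g)$ be a closed, oriented, simply connected Riemannian 4-manifold and $E$ an $SU(2)$ bundle over it. We fix an invariant inner product on $\g=\mathfrak{su}(2)$ and extend it complex bilinearly. An \emph{instanton} is an irreducible ASD connection $A$, and $M_k(X,g)$ is the moduli space of instantons with $c_2=k$. Put $D_A=d_A^*\oplus d_A^+$ and
\[
H^1_A=\ker D_A,\qquad H^2_A=\ker D_A^*=\{\omega\in\Omega^+(\ad): d_A\omega=0\}.
\]
The index of $D_A$ is $8k-3(1+b^+(X))$. We call $A$ \emph{regular} if $H^2_A=0$, and \emph{acyclic} if also $H^1_A=0$.

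A \emph{perturbation} is a section $h$ of $\mathrm{Hom}(\Lambda^-,\Lambda^+)$. If $h$ is small, let $g_h$ be the metric with the volume form of $g$ whose ASD forms are the $\eta+h\eta$, $\eta\in\Lambda^-$. Its self-dual forms are the $\eta+h^*\eta$, $\eta\in\Lambda^+$.

We use the following facts from the proof of the generic metrics theorem ([FU, Chapter 3], [DK, Section 4.3.4]). If $A$ is an instanton, a nonzero $d_A$-closed section of $\Lambda^\pm\otimes\ad$ has rank at least 2 on a dense open set. Hence for any nonempty open set $O\subset X$ there is a space $\mathfrak h$ of perturbations supported in $O$ such that $\tau\mapsto\tau F_A$ maps $\mathfrak h$ isomorphically onto a complement $Z$ of $\mathrm{im}\,d_A^+$. We always choose $O$ away from all marked points.

By the implicit function theorem, for $h$ small in $C^{2,\alpha}$ and small $\theta\in H^1_A$ there is a unique small $\tau(h,\theta)\in\mathfrak h$, and a unique $g_{h+\tau(h,\theta)}$-instanton $A(h,\theta)$ near $A$, such that $A(h,\theta)-A$ is in Coulomb gauge and has harmonic part $\theta$. If $H^1_A=0$ we write $A_h=A(h,0)$. In that case each $\omega\in H^2_A$ continues to a unique $\omega_h\in H^2_{A_h}$ which has the same pairing with $Z$.

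\subsection{The theorem}

\begin{Thm}\label{thm:main}
There are a closed, oriented, simply connected smooth 4-manifold $X$ and an integer $k_0$ with the following property. For any sequence of positive integers $(N_k)_{k>k_0}$ there is a $C^\infty$ metric $g$ on $X$ such that, for every $k>k_0$, at least $N_k$ connected components of $M_k(X,g)$ consist of regular instantons and are diffeomorphic to the sphere of dimension $8k-3(1+b^+(X))$.
\end{Thm}

The space of all irreducible connections modulo gauge is connected, and adding a framing does not change $\pi_0$. So the homological and the homotopical forms of the Atiyah--Jones conjecture, framed or unframed, all fail for $(X,g)$ when $N_k\geq2$.

\subsection{Folds}
For $\omega\in H^2_A$ set
\[
Q(a)=\frac12\int_X\ip{\omega\wedge[a\wedge a]}.
\]

\begin{Def}
A triple $(g,A,\omega)$ is a \emph{fold} if $A$ is a $g$-instanton, $H^2_A=\R\omega\neq0$, and $Q$ is positive definite on $H^1_A$.
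\end{Def}

For a fold we take $\mathfrak h=\R h_0$ with $\int\ip{\omega,h_0F_A}=1$, and regard $\tau$ as a real number. Pairing the ASD equation with $\omega$ gives $\tau(0,\theta)=Q(\theta)+O(|\theta|^3)$. So $\tau(h,\cdot)$ has a unique critical point $\theta(h)$ near $0$, and it is a nondegenerate minimum. A solution $A(h,\theta)$ fails to be regular exactly when $\theta$ is critical. We write $\tau(h)$ for the minimum value and $A_h=A(h,\theta(h))$. Then $(g_{h+\tau(h)},A_h,\omega_h)$ is again a fold, where $\omega_h$ is normalized by its pairing with $Z$. The Morse lemma gives:

\begin{Lem}\label{lem:sphere}
Let $(g,A,\omega)$ be a fold with $\dim H^1_A\geq2$. If $h$ and $\tau$ are small and $\tau>\tau(h)$, then the $g_{h+\tau h_0}$-instantons near $A$ are regular and form a small sphere, which is a connected component of the moduli space.
\end{Lem}

A compact component consisting of regular instantons persists, as a component, under all $C^3$-small changes of the metric.

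\subsection{Marked folds}
Write $x=(z,w)\in\C^2=\R^4$, $r=|x|$ and $t=\re w$, and let $\ell$ be the real line $\{(0,t)\}$. A \emph{source} is a distribution with finite support and values in $\Lambda^+\otimes\ad$. For the trivial connection on $\R^4$, let $a_S$ be the decaying solution of $Da=(0,S)$.

In its singular gauge the standard instanton of charge one on $\R^4$ is $a_{P\delta_0}+O(r^{-5})$, where $P\in\Lambda^+\otimes\g$ is a nonzero multiple of an isometry. Its component along the K\"ahler form is a nonzero multiple of a unit vector $\sigma\in\g$. Its $(0,2)$-component spans an eigenline $\C e\subset\g_\C$ of $\mathrm{ad}\,\sigma$. Thus $\sigma,e,\bar e$ is a basis of $\g_\C$ with $\ip{e,e}=\ip{e,\sigma}=0$.

A \emph{marking} of an instanton $A$ at a point $x_0$ consists of the following.
\begin{enumerate}
\item Oriented coordinates $(z,w)$ on a ball about $x_0$ in which $g$ is Euclidean. Then $\bar\partial_A$ is a holomorphic structure over this ball.
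\item An identification $(\ad)_{x_0}\cong\g$.
\item Holomorphic sections $s_1,s_2$ of $\ad\otimes\C$ over the ball with $s_1(x_0)=\sigma$ and $s_2(x_0)=\bar e$.
\end{enumerate}
We may shrink the ball at any time. Put
\[
\varphi=z^6(w^3s_1+z^3s_2)\,dz\wedge dw .
\]
Then $\re\varphi$ is closed and self-dual, and it vanishes to order 6 along $\{z=0\}\supset\ell$.

Let a subscript $t$ denote parallel transport along $\ell$ from $x_0$ to $(0,t)$. Consider the sources which take a self-dual form $\eta$ to
\begin{gather}
\ip{\eta(0,t),P_t},\qquad \ip{\eta(0,t),[\xi,P]_t}\quad(\xi\in\g),\label{eq:S0}\\
\ip{\nabla_v\eta(0,t),P_t}\quad(v\in\R^4).\label{eq:S1}
\end{gather}
They span an 8-dimensional space $T_t$. They describe the changes of scale, orientation and position of a small instanton at $(0,t)$. Let $\cS_n$ be spanned by the $t$-derivatives at $t=0$ of \eqref{eq:S0} up to order $n$, and of \eqref{eq:S1} up to order $n-1$. For $v$ tangent to $\ell$, \eqref{eq:S1} is the derivative of the first source in \eqref{eq:S0}, so $\cS_n/\cS_{n-1}$ has dimension 7. For a space $\cS$ of sources put
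\[
\cH(\cS)=\{a \text{ a distribution}: D_Aa\in0\oplus\cS\}\supset H^1_A .
\]
An element of $\cH(\cS_n+T_t)$, $t\ne0$, has a pole of order at most $n+3$ at $x_0$ and at most 4 at $(0,t)$.

We extend $Q$ to such elements. Suppose that $\omega-\re\varphi$ vanishes to order $2n+4$ at $x_0$, and to order 6 at $(0,t)$ if there is a pole there. Our sources are annihilated by $z^2$, so $z^2a^{0,1}$ is a $\bar\partial_A$-closed distribution on the ball. Write it as $\bar\partial_A\beta$ and put $\gamma=\beta/z^2$. Away from the poles $\ip{\varphi\wedge[\gamma,a]}$ is smooth, and its exterior derivative is $\ip{\varphi\wedge[a\wedge a]}$. For a ball $B$ containing the poles we define
\begin{equation}\label{eq:Q}
\begin{split}
2Q(a)={}&\int_{X\setminus B}\ip{\omega\wedge[a\wedge a]}+\int_B\ip{(\omega-\re\varphi)\wedge[a\wedge a]}\\
&+\re\int_{\partial B}\ip{\varphi\wedge[\gamma,a]} .
\end{split}
\end{equation}
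The integrals converge absolutely. Stokes' theorem gives the following properties.
\begin{itemize}
\item $Q(a)$ does not depend on $B$. It does not depend on $\beta$ either, since adding a holomorphic section to $\beta$ changes it by the pairing of the source with a multiple of $z^4$.
\item $Q(a)$ is unchanged by adding to $a$ a form $d_Au$ with poles of the same orders.
\item At distance $r'$ from $(0,t)$ we have $\beta=O(1/r')$, so the boundary term over a small sphere about that point tends to zero. Hence $B$ need only contain $x_0$. If $a$ is smooth at $x_0$, then $Q(a)$ is the ordinary integral.
\end{itemize}

\begin{Def}
A \emph{marked fold of order $n$} is a fold with a marking such that $\omega-\re\varphi=O(r^{2n+4})$ and $Q$ is positive definite on $\cH(\cS_n)$.
\end{Def}

To express vanishing by a fixed set of equations, trivialize the bundle near a point $x$ of the ball. Let $j^J_x\eta$ be the Taylor polynomial of degree less than $J$ of a self-dual form $\eta$, with each homogeneous part projected to the $d$-closed self-dual forms of that degree, orthogonally in $L^2(S^3)$. If $d_A\eta=0$, the leading term of $\eta$ is $d$-closed. In that case $j^J_x\eta=0$ if and only if $\eta$ vanishes to order $J$.

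When $A$ varies we vary $s_1,s_2$ smoothly with it, keeping fixed the coefficients of the monomials $z^iw^j$ in their Taylor series up to the order under consideration. The jet of the resulting form $\varphi_h$ depends only on the jet of $A_h$.

\subsection{Outline of the construction}
In Section 5 we construct a marked fold of order 50. We then repeat two steps.

\begin{description}
\item[Step A (Section 3)] Perturb the metric on very small annuli around $x_0$. This raises the order from $n$ to $n+1$, and produces points $x_1,\dots,x_N\in\ell$ at which new instantons can be held. The perturbation is small in $C^n$.
\item[Step B (Section 4)] For each $i$ separately, glue one small instanton at $x_i$. This gives $N$ folds of the next charge, each with its own threshold $\tau_i$. We adjust the sizes so that $\tau_2,\dots,\tau_N$ lie just below $\tau_1$. At $\tau=\tau_1$ the last $N-1$ folds have opened into spheres, and the first is a marked fold with which we continue.
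\end{description}

\section{Main Estimates}

\subsection{The flat model}
We work with the trivial connection on $\R^4$. For an integer $M\geq6$ put
\[
f=w^3\sigma+z^3\bar e,\qquad \varphi^0=z^Mf\,dz\wedge dw,\qquad \omega^0=\re\varphi^0,\qquad m=M+3 .
\]
Let $\mathfrak P$ be the space of perturbations which are supported in the annulus $\{1<r<2\}$ and are $L^2$-orthogonal to all polynomials of degree less than $M$. For $h$ supported in the annulus, let $\delta_h\omega$ be the closed decaying 2-form with ASD part $h^*\omega^0$. If $S$ is a source in the unit ball and $F_S=(da_S)^-$, then $\int\ip{\delta_h\omega\wedge da_S}=0$ gives
\begin{equation}\label{eq:jet}
\ip{S,\delta_h\omega}=\re\int z^M\,dz\wedge dw\wedge h\ip{f,F_S}.
\end{equation}

\begin{Lem}\label{lem:jets}
For distinct points $x_i$ of the unit ball and any integers $J_i$, the map $h\mapsto(j^{J_i}_{x_i}\delta_h\omega)_i$ is surjective on $\mathfrak P$.
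\end{Lem}

\begin{proof}
A linear functional on the target is a source $S$. Suppose it annihilates the image. By \eqref{eq:jet}, $z^M\ip{f,F_S}$ agrees on the annulus with a polynomial of degree less than $M$. This polynomial vanishes to order $M$ along $z=0$, so it is zero. Thus
\[
\ip{\bar e,F_S}=-(w/z)^3\ip{\sigma,F_S}.
\]
Both components of $F_S$ are closed, so $d(w/z)\wedge\ip{\sigma,F_S}=0$. A nonzero real ASD form is nondegenerate. Hence $\ip{\sigma,F_S}=0$, and then $F_S=0$ on the annulus. By analyticity $a_S$ is closed away from the $x_i$, so it is exact near small spheres about them. By Stokes' theorem the part of $S$ at $x_i$ annihilates every closed self-dual polynomial. Therefore $S=0$.
\end{proof}

Next we describe the homogeneous part $\cH^0_n$ of degree $-n-3$ of $\{a_S:S\in\cS_n\}$, for $n\geq1$. It has dimension 7. Put $G=r^{-2}$. After normalizing $e$, its elements are the real forms $a$ with
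\[
a^{0,1}=u_w\,d\bar z-u_z\,d\bar w+i\bar\partial V,
\]
where
\begin{equation}\label{eq:modes}
\begin{gathered}
u=Ue+c\,\bar q\,\sigma\,\partial_t^nG,\qquad V=V_0\sigma+(qe+\bar q\bar e)\,\partial_t^nG,\\
U=\partial_t^{n-1}(\mu_+\partial_w+\mu_-\partial_{\bar w}+v\partial_z+\bar v\partial_{\bar z})G,\qquad \mu_\pm=b_1+i(b_2\pm b_3).
\end{gathered}
\end{equation}
The real parameters $b_1,b_2,b_3$ correspond to scaling, rotation about $\sigma$, and translation in the direction $\im w$. The complex parameters $q$ and $v$ correspond to the other rotations and to translation in $z$. The constant $c$ is nonzero. The real function $V_0$ is smooth away from $0$, and we will not need its formula.

The function
\[
\gamma_0=\frac{\bar w}{z\,r^2}=\frac1{zw}-\frac{\bar z}{w\,r^2}
\]
satisfies $\bar\partial\gamma_0=G_w\,d\bar z-G_z\,d\bar w$ and $\partial_{\bar w}\gamma_0=-G_z$ for $z\neq0$. So we can take $\gamma$ to be $iV$ plus the expression for $u$ with $G$ replaced by $\gamma_0$. Write $F=da$.

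The next lemma is the key to the construction.

\begin{Lem}\label{lem:key}
Let $a_1,\dots,a_p\in\cH^0_n$, $n\geq1$, and let $R$ be a smooth real $\g$-valued 2-form on the annulus. Put $\Gamma=R+\sum_j[\gamma_j,F_j]$. If $\ip{f,\Gamma}=0$, then every $a_j$ is zero.
\end{Lem}

\begin{proof}
We expand in $z,\bar z$ near $\{z=0\}$ and omit the index $j$ in sums. The hypothesis is
\begin{equation}\label{eq:rel}
w^3\ip{\sigma,\Gamma}=-z^3\ip{\bar e,\Gamma}.
\end{equation}
Put $G_0=|w|^{-2}$, so that $G=G_0-|z|^2G_0^2+O(|z|^4)$.

\emph{Step 1.} Since $z^2\Gamma$ is smooth, \eqref{eq:rel} shows that $\ip{\sigma,\Gamma}$ is bounded. The $\bar e$-component of $\gamma$ is smooth. Hence $\sum\gamma^eF^{\bar e}$ is bounded, where superscripts denote components. Up to a smooth function,
\[
\gamma^e=(-1)^n(n-1)!\Bigl(\frac{n\mu_+}{z\,w^{n+1}}+\frac{v}{z^2w^n}\Bigr).
\]
The coefficient of $dz\wedge d\bar w$ in $F$ is $-u_{zz}-\bar u_{\bar w\bar w}+2iV_{z\bar w}$. Modulo multiples of $\bar z$, its $\bar e$-component is
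\[
-\partial_{\bar w}^2\partial_t^{n-1}\bigl(\bar\mu_+\partial_{\bar w}G_0+\bar\mu_-\partial_wG_0-\bar v\,z\,G_0^2\bigr).
\]
Recall that $\partial_t=\partial_w+\partial_{\bar w}$. The coefficient of $z^{-1}w^{-n-2}\bar w^{-n-3}$ in the product of the last two displayed expressions is
\[
-(n-1)!\,(n+2)!\,\bigl(n|\mu_+|^2+|v|^2\bigr).
\]
These numbers sum to zero, so $\mu_+=v=0$ for every $j$. Thus $b_1=0$, $b_2=-b_3$ and $\mu_-=-2ib_3$.

\emph{Step 2.} Now $z\Gamma$ is smooth, so $\ip{\sigma,\Gamma}=O(|z|^2)$ by \eqref{eq:rel}. As $R$ and $F$ are real, the imaginary part of $\ip{\sigma,\Gamma}$ is $\sum\ip{\sigma,[\im\gamma,F]}$. The part of $\im\gamma$ orthogonal to $\sigma$ is $ye+\bar y\bar e$, where
\[
y=b_3\,\partial_t^{n-1}G_z+q\,\partial_t^nG,
\]
and $F=2i\,\partial\bar\partial\im\gamma$. Therefore $\im\ip{\sigma,\Gamma}$ is a nonzero constant times
\begin{equation}\label{eq:imag}
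\sum(y\,\partial\bar\partial\bar y-\bar y\,\partial\bar\partial y).
\end{equation}
Put $L=\partial_t^{n-1}G_0^2$. The coefficient of $dz\wedge d\bar w$ in \eqref{eq:imag} is
\[
\sum\bigl(-b_3\,q\,L_{\bar w}\,\partial_t^nG_0+b_3^2\,\bar z\,L\,L_{\bar w}\bigr)+O(|z|^2).
\]
The term in $\bar z$ shows that $b_3=0$ for every $j$.

\emph{Step 3.} Now $y=q\,\partial_t^nG$, so \eqref{eq:imag} vanishes identically. By \eqref{eq:rel}, the form $(z/w)^3\ip{\bar e,\Gamma}$ is real. The only pole of $\gamma$ is in its $\sigma$-component, and \eqref{eq:modes} gives
\[
(z/w)^3\ip{\bar e,\Gamma}=c'\,z^2w^{-n-4}\Bigl(\sum|q|^2\Bigr)\,i\partial\bar\partial\,\partial_t^nG+O(|z|^3),\qquad c'\neq0 .
\]
The form $i\partial\bar\partial\,\partial_t^nG$ is real and does not vanish identically along $z=0$. Since the argument of $z$ is arbitrary, $q=0$ for every $j$.
\end{proof}

\begin{Rem}\label{rem:detect}
A nonzero homogeneous source $S\in\cS_n$ cannot annihilate all closed self-dual polynomials. This is clear in order zero. In higher order such a source would have $F_S=0$ away from $0$, because $F_S(x)$ is the pairing of $S$ with forms which are closed and self-dual near $0$. This contradicts Lemma \ref{lem:key} with $R=0$.
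\end{Rem}

Let $M=6$ and $n\geq50$. For $a\in\cH^0_n$ let $\delta_ha$ be a smooth $O(r^{-3})$ solution of $d^+\delta_ha=hF$. Let $\delta_hQ(a)$ be the first variation of \eqref{eq:Q}, with $B=\{r<1/2\}$, when $\omega^0$ varies by $\delta_h\omega$, $a$ varies by $\delta_ha$, and $\varphi^0$ is fixed. So that this makes sense for every $h$, we agree to subtract from $\omega-\re\varphi$ its Taylor polynomial of degree less than $2n+4$ in the integral over $B$.

\begin{Prop}\label{prop:flat}
There is $h\in\mathfrak P$ such that $\delta_h\omega=O(r^{2n+4})$ at $0$ and $\delta_hQ$ is positive definite on $\cH^0_n$.
\end{Prop}

\begin{proof}
We first compute $\delta_hQ(a)$ when $\delta_h\omega=O(r^{2n+4})$. Extend $\frac12[a\wedge a]$ across $0$ to a distribution $W$ of order $2n+2$. Choose a decaying $b$ with $d^+b=-W^+$, and put $R_a=db+W$. This is real and ASD, and smooth away from $0$. The variation of $\omega$ contributes
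\[
\int\ip{\delta_h\omega\wedge W}=\int\ip{\delta_h\omega\wedge R_a}=-\int\ip{\omega^0\wedge hR_a}.
\]
The variation of $a$ contributes
\[
\re\int_{\R^4\setminus B}\ip{\varphi^0\wedge[a\wedge\delta_ha]}+\re\int_{\partial B}\ip{\varphi^0\wedge[\gamma,\delta_ha]}
=-\re\int\ip{\varphi^0\wedge[\gamma,hF]} .
\]
Here the two terms in the variation of the boundary integral are equal by integration by parts on $\partial B$. There is no boundary term at infinity because $n>7$. Hence
\begin{equation}\label{eq:dQ}
\delta_hQ(a)=-\re\int z^6\,dz\wedge dw\wedge h\ip{f,R_a+[\gamma,F]}.
\end{equation}

Suppose the proposition is false. Then a linear space of quadratic forms misses the open cone of positive definite ones. By separation there are nonzero $a_1,\dots,a_p$ such that $\sum\delta_hQ(a_j)=0$ for all admissible $h$. Admissibility consists of finitely many linear conditions. By \eqref{eq:jet} and \eqref{eq:dQ} there are a source $S$ and a polynomial $\Pi$ of degree less than 6 such that, on the annulus,
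\[
z^6\Bigl\langle f,\ F_S+\sum R_{a_j}+\sum[\gamma_j,F_j]\Bigr\rangle=\Pi .
\]
The terms of $\Pi$ of order less than 6 in $(z,\bar z)$ come from $z^6\ip{f,\sum[\gamma_j,F_j]}$, which is homogeneous of negative degree $3-2n$. So $\Pi=0$. This contradicts Lemma \ref{lem:key}.
\end{proof}

\subsection{Perturbations on a small annulus}
Let $g$ be Euclidean near $x_0$, and use the radial gauge of $A$ there. For $h\in\mathfrak P$ we apply the perturbation $\varepsilon h(x/s)$ with $s$ small. A dot denotes $\partial/\partial\varepsilon$ at $\varepsilon=0$. For a form $\eta$, the expression $\eta(sx)$ means that its coefficients are evaluated at $sx$.

\begin{Lem}\label{lem:first}
Suppose that $(g,A,\omega)$ is a fold, or that $H^1_A=0$ and $\omega\in H^2_A$. Suppose $\omega=\omega^0+O(r^{m+1})$. Then
\[
|\dot A|\leq Cs^{m+1}(r+s)^{-m},\qquad|\dot\omega|\leq Cs^m,
\]
and $s^{-m}\dot\omega(sx)\to\delta_h\omega$ in $C^\infty_{\rm loc}(\R^4)$ as $s\to0$.
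\end{Lem}

\begin{proof}
Put $h'=h(x/s)+\dot\tau$, where $\dot\tau\in\mathfrak h$. The linearized equations are
\[
d_A^+\dot A=h'F_A,\qquad d_A\dot\omega=-[\dot A\wedge\omega],\qquad\dot\omega^-=h'^*\omega .
\]
Since $h$ annihilates polynomials of degree less than $M$, the pairing of $h(x/s)$ with a fixed smooth tensor is $O(s^{M+4})=O(s^{m+1})$. So $\dot\tau=O(s^{m+1})$. The $j$-th derivatives of the Green kernel of $D_A$ are $O(\mathrm{dist}^{-3-j})$. Taylor's formula then gives the stated bound for the part of $\dot A$ orthogonal to $H^1_A$. Pair the second equation with $H^1_A$. As $Q$ is nondegenerate, the harmonic part of $\dot A$ is $O(s^{m+1})$. This proves the first bound.

It follows that $[\dot A\wedge\omega]=O(s^{m+1})$. So, up to $O(s^{m+1})$, $\dot\omega$ is obtained from $h(x/s)^*\omega$ alone by the Green kernel. After rescaling, the kernel converges to the Euclidean one and $s^{-m}\omega(sx)\to\omega^0$. Interior estimates give the convergence of derivatives.
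\end{proof}

For a marked fold let $\widetilde\cH_n$ be the space of $a$ with $D_Aa\in0\oplus(\cS_n+Z)$. An element is determined by its source and by its pairing with $H^1_A$, and these can be prescribed freely. Keeping these coordinates fixed, we continue $a$ to an element $a_\varepsilon$ for the perturbed fold. The limit $a^0\in\cH_n^0$ of $s^{n+3}a(sx)$ vanishes exactly when $a\in\widetilde\cH_{n-1}$. We define $Q_\varepsilon$ by \eqref{eq:Q} with $B=\{r<s/2\}$, with the Taylor polynomial subtracted as above.

\begin{Lem}\label{lem:scale}
Consider a fold with a marking such that $\omega-\re\varphi=O(r^{2n+4})$, $n\geq50$. Let $h$ range over a bounded set in a finite dimensional subspace of $\mathfrak P$, with $M=6$. For $|\varepsilon|\leq s^{40}$ and $s\to0$,
\begin{align}
s^{-9}(\omega_\varepsilon-\re\varphi_\varepsilon)(sx)&=s^{-9}(\omega-\re\varphi)(sx)+\varepsilon\,(\delta_h\omega+o(1)),\label{eq:sc1}\\
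Q_\varepsilon(a_\varepsilon)&=Q(a)+\varepsilon s^{7-2n}\bigl(\delta_hQ(a^0)+o(1)\bigr).\label{eq:sc2}
\end{align}
The first formula holds in $C^\infty(\{r\leq3/4\})$, together with its first derivative in $h$. The second is uniform for $a$ in bounded subsets of $\widetilde\cH_n$.
\end{Lem}

\begin{proof}
We first find the derivatives at $\varepsilon=0$. By Lemma \ref{lem:first}, the variation $s\dot A(sx)$ of the rescaled connection is $O(s^2)$. Hence the variations of the rescaled sections $s_1,s_2$ and of the rescaled sources tend to zero. This gives the derivative in \eqref{eq:sc1}.

The equation for $\dot a$ is
\[
d_A^+\dot a\equiv h'\,d_Aa-[\dot A\wedge a]^++\dot S\pmod Z,
\]
with a similar equation for $d_A^*\dot a$. After rescaling, the terms containing $\dot\tau$, $\dot A$ and $\dot S$ tend to zero, as distributions near $0$ and in $L^1$ outside a neighborhood of $0$. Applying the Green kernel, we find $s^{n+3}\dot a(sx)\to\delta_ha$, and $|\dot a|\leq Cs^{-n}r^{-3}$ for $r\geq s/2$. Now differentiate \eqref{eq:Q}, rescale, and multiply by $s^{2n-7}$. The integrand outside the ball is dominated by $C(r^{-2n-6}+r^{3-n})$, which is integrable. The terms on the ball and its boundary converge too. This gives the derivative in \eqref{eq:sc2}.

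It remains to bound second derivatives, and a crude bound is enough. The perturbation $s^3h(x/s)$ is small in $C^{2,\alpha}$. So $A_\varepsilon$ and $\omega_\varepsilon$ are smooth functions of $\varepsilon h/s^3$, with derivatives bounded in $C^{1,\alpha}(X)$ independently of $s$. Interior estimates give bounds in all rescaled $C^j$ norms on compact subsets of $\{r<s\}$. Write $a_\varepsilon$ as a local solution, cut off at scale $s$, plus a remainder. This shows that $s^{n+4}a_\varepsilon$ and its derivatives in $\varepsilon h/s^3$ are bounded on $\{r\geq s/4\}$, and are bounded with a pole of order $n+3$ on the rescaled ball. Hence the second order remainders in \eqref{eq:sc1} and \eqref{eq:sc2} are $O(\varepsilon^2s^{-15})$ and $O(\varepsilon^2s^{-2n-20})$. Both are negligible for $|\varepsilon|\leq s^{40}$.
\end{proof}

\begin{Def}\label{def:prepared}
A marked fold of order $n$ is \emph{prepared} at distinct points $x_i=(0,t_i)\neq x_0$ of its ball, $1\leq i\leq N$, if the following hold.
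\begin{enumerate}
\item $\omega$ vanishes to order 6 at each $x_i$.
\item $Q$ is positive definite on each $\cH(\cS_n+T_{t_i})$.
\item There is a finite dimensional space of perturbations, supported away from $O$ and from $x_0,\dots,x_N$, on which the map
\[
h\mapsto\bigl(j_{x_0}^{2n+4}(\omega_h-\re\varphi_h),\ j^6_{x_1}\omega_h,\ \dots,\ j^6_{x_N}\omega_h\bigr)
\]
has invertible derivative at $0$.
\end{enumerate}
\end{Def}

\begin{Prop}\label{prop:A}
Given a marked fold of order $n\geq50$ and an integer $N$, there is a marked fold of order $n+1$ on the same bundle which is prepared at $N$ points, and whose metric is as close as we like to the given one in $C^n$.
\end{Prop}

\begin{proof}
\emph{Raising the order of vanishing.} Let $J\geq 2n+4$. The first term on the right of \eqref{eq:sc1} is $O(s^{2n-5})$. By Lemma \ref{lem:jets} and the inverse function theorem we can solve $j^J_{x_0}(\omega_\varepsilon-\re\varphi_\varepsilon)=0$ with $\varepsilon=s^{2n-5}$ and $h$ bounded. By \eqref{eq:sc2}, $Q$ changes by $O(s^2)$ on $\widetilde\cH_n$, so it stays positive on $\cH(\cS_n)$. The $C^n$ norm of the perturbation is $O(s^{n-5})$. Thus we may assume that $\omega-\re\varphi=O(r^J)$ with $J$ as large as we wish.

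\emph{Raising $n$.} Take $J\geq2n+6$. Let $\zeta(a)\in Z$ be the $Z$-component of $D_Aa$. For large $K_1$ the form $Q+K_1|\zeta|^2$ is positive definite on $\widetilde\cH_n$. Let $h_*$ be given by Proposition \ref{prop:flat} for $n+1$. For large $K_2$,
\[
Q(a)+K_1|\zeta(a)|^2+K_2\,\delta_{h_*}Q(a^0)
\]
is positive definite on $\widetilde\cH_{n+1}$. Apply Lemma \ref{lem:scale} for $n+1$ with $\varepsilon=K_2s^{2n-5}$. By Lemma \ref{lem:jets} there is $h=h_*+o(1)$ with $j_{x_0}^{2n+6}(\omega_\varepsilon-\re\varphi_\varepsilon)=0$. The functional $\zeta$ changes by $o(1)$. By \eqref{eq:sc2} we get a marked fold of order $n+1$ when $s$ is small. Again the perturbation is $O(s^{n-5})$ in $C^n$.

\emph{Preparing the points.} Put $n'=n+1$. By the first two steps we may assume that the fold has order $n'+2$ and that $\omega-\re\varphi=O(r^J)$, where $J$ is very large compared with $n'$. Fix distinct $t_i'\in(0,1/4)$ and put $t_i=st_i'$. By Lemma \ref{lem:jets} and \eqref{eq:sc1}, a perturbation with $\varepsilon=s^{J-9}$ and $h$ bounded makes $\omega_\varepsilon-\re\varphi_\varepsilon$ vanish to order $2n'+4$ at $x_0$ and to order 6 at each $x_i$, and it is a nondegenerate solution of these equations. Since $\varphi_\varepsilon$ vanishes to order 6 along $\ell$, conditions (1) and (3) hold.

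Suppose that (2) fails for a sequence $s\to0$. Taking divided differences in $t$, we find a basis of $\cS_{n'}+T_{t_i}$ which converges to linearly independent elements of $\cS_{n'+2}$. Use this basis to normalize elements $a_\varepsilon$ with $Q_\varepsilon(a_\varepsilon)\leq0$. Let $a_s$ be the solution modulo $Z$ for the unperturbed fold which has the same coordinates. A subsequence of $a_s$ converges to a nonzero $a\in\cH(\cS_{n'+2})$, and $|a_s|\leq Cr^{-n'-5}$ for $r\geq s/2$.

The coefficients of the divided differences are bounded by a power of $1/s$ which depends only on $n'$. Evaluate $Q_\varepsilon(a_\varepsilon)$ with $B=\{r<s/2\}$. With an error $O(s^{J-C(n')})$ we may drop the integral over $B$, and replace the perturbed data by $\omega,\varphi,a_s$ in the other two terms. By Stokes' theorem we then move the boundary term to a sphere of fixed radius. Dominated convergence gives $Q_\varepsilon(a_\varepsilon)\to Q(a)>0$, a contradiction.
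\end{proof}

\section{The Gluing Construction}

\subsection{Bubbles}
We glue two kinds of \emph{bubbles} $(Y,I)$. In both, $Y$ has one end, which is isometric to the exterior of a ball in $\R^4$, and $I$ is an ASD connection.
\begin{enumerate}
\item[(a)] $Y=\R^4$ and $I$ is the standard instanton.
\item[(b)] $Y$ is obtained by inversion from a closed manifold with an acyclic instanton, at a point where the metric is flat and the curvature has rank at least 2.
\end{enumerate}
This is the conformal connected sum of [D2], [DK, Section 7.2] and [Ts]. On the end $I=a_{P\delta_0}+O(r^{-4})$. In case (b), $P$ is a multiple of the curvature at the point of inversion. By rotating the end and changing the framing we can move $P$ in its $SO(3)\times SO(3)$ orbit.

The operator $D_I^*$ has no decaying kernel. The decaying kernel $K$ of $D_I$ is the tangent space of the framed moduli space. It has dimension 8 in case (a). In case (b) it consists of the forms $d_Iu$, where $u$ is harmonic and tends to some $\xi\in\g$. The space $K$ has a basis of elements which are asymptotic to homogeneous fields, their \emph{tails}. The tails have degree $-3$, except for the four translations in case (a), which have degree $-4$. The tail of $\kappa\in K$ solves $Da=S^\sharp(\kappa)$ for an $\Omega^0\oplus\Omega^+$-valued distribution $S^\sharp(\kappa)$ supported at $0$. Its self-dual part defines an isomorphism of $K$ onto $T_0$ in case (a), and onto $[\g,P]\delta_0$ in case (b).

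Let $A$ be an instanton on $X$, and let the metric be Euclidean near finitely many gluing points. We allow a parameter $p$ in a small closed ball of a Euclidean space. It determines a background $A_p=A(h,\theta)$, with $h$ supported away from the gluing points, and the framings. At each point we attach a bubble scaled by $\lambda$, with connection $I_\lambda$. Let $N_\lambda$ be the union of the bubble with a ball of small fixed radius. In this section $r$ is the distance to the gluing point. Put $\rho=r+\lambda$, extended by a constant of size $\lambda$ over the compact part of the bubble. We write $\norm{u}_\delta$ for the scale invariant H\"older norm based on $\sup\rho^{-\delta}|u|$, of class $C^{1,\alpha}$ on the domain of an operator and $C^{0,\alpha}$ on its target.

In the radial gauge of $A_p$, cut off $A_p$ at $r\sim\lambda$, cut off $I_\lambda$ outside $N_\lambda$, and add the two. The resulting connection $A^0_\lambda$ satisfies $|F^+|\leq C\lambda^2\rho^{-2}$.

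We use a standard estimate. Let $\delta\notin\mathbb Z$, and let $L$ be $D$ or $D^*$ for a connection which differs from $I_\lambda$ by $O(\rho)$ on $N_\lambda$. Let $\Pi$ consist of integrals over $Y$ against compactly supported sections, which form coordinates on the space of $O(r^\delta)$ solutions on $Y$. Then on $N_\lambda$
\begin{equation}\label{eq:weighted}
\norm{u}_\delta\leq C\bigl(\norm{Lu}_{\delta-1}+\norm{u}_{\rm out}+\lambda^{-\delta}|\Pi u|\bigr),
\end{equation}
where $\norm{u}_{\rm out}$ is the norm on a fixed collar of $\partial N_\lambda$ and $C$ is independent of $\lambda$. Indeed, rescale a sequence of counterexamples at a point where the weighted supremum is nearly attained. The limit is a nonzero $O(r^\delta)$ solution on the punctured ball, on $\R^4\setminus\{0\}$, or on $Y$. The first vanishes on the collar, which is impossible by unique continuation. The second is impossible since $\delta\notin\mathbb Z$, and the third is excluded by $\Pi$.

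\begin{Lem}\label{lem:glue}
For small $\lambda$ there is an instanton $A_\lambda=A^0_\lambda+b$ for the glued metric with perturbation $h+\tau_\lambda$, $\tau_\lambda\in\mathfrak h$. It depends continuously on $(p,\lambda)$, and
\[
\norm{b}_{-1/4}\leq C\lambda^{5/4},\qquad\norm{b}_{-3/2}+|\tau_\lambda-\tau(h,\theta)|\leq C\lambda^2 .
\]
In particular $A_\lambda-I_\lambda=O(\rho)$ on $N_\lambda$, and $A_\lambda\to A_p$ smoothly away from the gluing points.
\end{Lem}

\begin{proof}
We require $d^*_{A^0_\lambda}b=0$, $\Pi b=0$, and the vanishing of $\dim H^1_A$ integrals of $b$ which are supported away from the gluing points and form coordinates on $H^1_A$. The linearized problem for $(b,\tau)$ has index zero, since each bubble adds $\dim K$ to the index of $D$. For $-3<\delta<0$ it has a uniformly bounded inverse, by the argument for \eqref{eq:weighted}. In that argument a limit on $X$ has removable singularities, so $\tau=0$ by the choice of $\mathfrak h$, and then $b=0$.

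The error term is $O(\lambda^{5/4})$ for $\delta=-1/4$, and multiplication is uniformly bounded for this weight. The contraction mapping theorem gives the solution. For $\delta=-3/2$ the error term is $O(\lambda^2)$ and the quadratic terms can be absorbed, which gives the second bound.
\end{proof}

For a basis element $\kappa\in K$ with tail of degree $-d$, put $\kappa^\lambda=\lambda^{-d}\kappa(x/\lambda)$, and extend linearly.

\begin{Lem}\label{lem:limits}
Let $\lambda\to0$ along a sequence for which $p$ converges.

\emph{(i)} Suppose $D_{A_\lambda}a_\lambda=0$ on $N_\lambda$ and $\norm{a_\lambda}_{\rm out}\leq1$. Then
\[
a_\lambda=\kappa^\lambda+a',\qquad|\kappa|\leq C,\qquad|a'|\leq C\rho^\delta,
\]
where $\kappa\in K$ depends on $\lambda$, and $\delta=-5/2$ in case \emph{(a)}, $\delta=-3/2$ in case \emph{(b)}. A subsequence converges to a solution of $D_{A_p}a=S^\sharp(\lim\kappa)$.

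\emph{(ii)} Suppose $D^*_{A_\lambda}u_\lambda=0$ on $N_\lambda$ and $\norm{u_\lambda}_{\rm out}\leq1$. Then $u_\lambda$ is uniformly bounded. A subsequence converges to a smooth solution $u$ on the ball which annihilates $S^\sharp(K)$. On $Y$ it converges to a bounded solution whose value at infinity is the value of $u$ at the gluing point.
\end{Lem}

\begin{proof}
(i) Choose $\kappa$ so that $\Pi a'=0$. We have $|D_{A_\lambda}\kappa^\lambda|\leq C|\kappa|\rho^{-3}$ in case (a), and $\leq C|\kappa|\rho^{-2}$ in case (b). So \eqref{eq:weighted} gives $\norm{a'}_\delta\leq C(1+|\kappa|)$. If $|\kappa|\to\infty$, then $a_\lambda/|\kappa|$ converges to a solution with a nonzero pole which vanishes on the collar. This is impossible. Thus the limit of $a_\lambda$ is a tail plus $O(r^{-5/2})$, and the latter term produces no source.

(ii) Argue in the same way with $\delta=1/2$. The solutions on $Y$ of this growth are bounded, and are determined by their values at infinity. So $u_\lambda$ is such a solution plus $O(\rho^{1/2})$. This proves everything but the orthogonality. Let $\chi$ be a cut-off function supported in $N_\lambda$, and let $a$ be the tail of $\kappa$. Then $\int\ip{D_{A_\lambda}(\chi\kappa^\lambda),u_\lambda}=0$. The integrand is $O(\rho^{-3})$, so in the limit $\ip{D_{A_p}(\chi a)-S^\sharp(\kappa),u}=0$. The first term pairs to zero with $u$.
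\end{proof}

The space $H^2$ of a glued instanton is usually zero. We need a substitute which varies continuously. Let $S^\sharp$ be the sum of the spaces $S^\sharp(K)$ over the bubbles. At $p=0$ the space $\{a:D_Aa\in S^\sharp+Z\}$ has dimension $\dim H^1_A+\dim S^\sharp$. Choose a space $\Theta$ of smooth 1-forms, supported away from $x_0$ and the sets $N_\lambda$, which is dual to it.

\begin{Lem}\label{lem:extended}
For small $p$ and $\lambda$ there is a unique $u_\lambda\in\Omega^0\oplus\Omega^+$ with prescribed pairing with $Z$ such that $\nu_\lambda:=D^*_{A_\lambda}u_\lambda$ lies in $\Theta$. It is continuous in $(p,\lambda)$. As $\lambda\to0$ it converges, uniformly in $p$ and smoothly away from the gluing points, to the unique $u_0$ with the same pairing such that $D^*_{A_p}u_0\in\Theta$ and $u_0\perp S^\sharp$.
\end{Lem}

\begin{proof}
Both linear problems have index zero. Consider a homogeneous solution of the second one at $p=0$. Since $u_0$ annihilates $S^\sharp+Z$, the form $D_A^*u_0\in\Theta$ annihilates the space dual to $\Theta$, so it vanishes. Then $u_0\in H^2_A$ and $u_0\perp Z$, so $u_0=0$. Hence the second problem is uniquely solvable for small $p$. By Lemma \ref{lem:limits}(ii), solutions of the first problem which are normalized away from the gluing points converge to nonzero solutions of the second. The remaining assertions follow.
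\end{proof}

We write $\omega_\lambda$ for the self-dual part of $u_\lambda$. If $\nu_\lambda=0$, then $u_\lambda=\omega_\lambda\in H^2_{A_\lambda}$.

\subsection{Adding one instanton}
Let $(g,A,\omega)$ be a marked fold of order $n$, prepared at $x_1,\dots,x_N$. Fix $i$, and glue one bubble of type (a) at $x_i$, with orientation $P_{t_i}$. The parameter is $p=(h,\theta)$, with $h$ as in Definition \ref{def:prepared}(3). We give $u_\lambda$ the same pairing with $Z$ as $\omega$.

Let $\mathcal V$ be the space of closed self-dual polynomial forms of degree less than 6 on $\R^4$ which are annihilated by $T_0$. For $s>0$ let $\pi_s\eta\in\mathcal V$ be the $L^2$ projection of $\eta$ on the sphere of radius $s$ about $x_i$, in the radial gauge. The elements of $\mathcal V$ have harmonic coefficients. So for smooth $\eta$, $\pi_s\eta$ tends to a limit $\pi_0\eta$ as $s\to0$, namely the projection of the Taylor polynomial, degree by degree. A closed form with $\pi_0\eta=0$ which is annihilated by $T_{t_i}$ vanishes to order 6.

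\begin{Lem}\label{lem:decay}
Suppose $\nu_\lambda=0$ and $\pi_s\omega_\lambda=0$, where $s\geq\lambda^{9/10}$. Then $|\omega_\lambda|\leq C(r+s)^{11/2}$ on $N_\lambda$.
\end{Lem}

\begin{proof}
Put $\mu(r')=\sup_{r\leq r'}|\omega_\lambda|$. The metric is flat on $N_\lambda$, so $|\omega_\lambda|$ is subharmonic by the Weitzenb\"ock formula, and this supremum is attained at $r=r'$. Suppose that the maximum of $\mu(r')/r'^{11/2}$ over $r'\geq s$ is unbounded along a sequence. Then it is attained at radii $r'\to0$. Rescale by $r'$ and divide by $\mu(r')$. Since $\lambda/r'\to0$, the connections converge to the trivial one away from $0$.

The limit is a nonzero closed self-dual form, bounded near $0$ and $O(r^{11/2})$ at infinity. So it is a polynomial of degree less than 6. It lies in $\mathcal V$ by the proof of Lemma \ref{lem:limits}(ii). If $s/r'\to0$, it is $O(r^{11/2})$ at $0$. Otherwise its projection to $\mathcal V$ vanishes. In both cases it is zero, a contradiction.
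\end{proof}

\begin{Prop}\label{prop:child}
Suppose that $p$ and $\lambda$ are small, $\nu_\lambda=0$, and $\pi_s\omega_\lambda=0$ for $s=\lambda^{9/10}$.
\begin{enumerate}
\item $(g_{h+\tau_\lambda h_0},A_\lambda,\omega_\lambda)$ is a fold. If also $j^{2n+4}_{x_0}(\omega_\lambda-\re\varphi_\lambda)=0$, it is a marked fold of order $n$.
\item $\tau(h)-\tau_\lambda\geq c\lambda^4$ for a constant $c>0$.
\end{enumerate}
\end{Prop}

\begin{proof}
We argue with sequences $(p,\lambda)\to0$. Along them $\omega_\lambda\to\omega$.

(1) By Lemma \ref{lem:limits}(ii), $\dim H^2_{A_\lambda}\leq\dim H^2_A=1$. Suppose $Q(a_\lambda)\leq0$ for nonzero $a_\lambda$ in $H^1_{A_\lambda}$, or in $\cH(\cS_n)$ in the marked case. Normalize the sum of the size of the source and the norm of $a_\lambda$ outside small fixed balls about $x_0$ and $x_i$. By Lemma \ref{lem:limits}(i) we get a nonzero limit. Its Coulomb representative $a$ lies in $\cH(\cS_n+T_{t_i})$. It is nonzero, since $\kappa$ is determined by the self-dual part of $S^\sharp(\kappa)$.

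Near $x_i$ we have $|a_\lambda|\leq C\rho^{-4}$. By Lemma \ref{lem:decay},
\[
\int_{r<r'}|\omega_\lambda||a_\lambda|^2\leq C\bigl(r'^{3/2}+\lambda^{99/20-4}\bigr).
\]
Away from $x_i$ all the terms of \eqref{eq:Q} converge, if we take for $B$ a small ball about $x_0$. Hence $Q(a_\lambda)\to Q(a)$. This is positive by Definition \ref{def:prepared}(2), a contradiction.

(2) Away from $x_i$ the two bundles are identified, so we can form $a_\lambda=A_h-A_\lambda$. Put $\eta=\lambda^2+|\theta-\theta(h)|$. By Lemma \ref{lem:glue}, $|a_\lambda|\leq C\eta\,r^{-1}\rho^{-2}$. Pair the identity
\[
F_{A_h}=F_{A_\lambda}+d_{A_\lambda}a_\lambda+\tfrac12[a_\lambda\wedge a_\lambda]
\]
with $\omega_\lambda$. The singularity at $x_i$ is too weak to give a boundary term, and the two conformal structures differ only by $(\tau(h)-\tau_\lambda)h_0$. We obtain
\[
(\tau(h)-\tau_\lambda)(1+o(1))=\frac12\int_X\ip{\omega_\lambda\wedge[a_\lambda\wedge a_\lambda]}.
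\]
Pass to a subsequence with $\lambda^2/\eta\to l$ and $a_\lambda/\eta\to a$. Then $d_A^+a\equiv-lP_{t_i}\delta_{x_i}$ modulo $Z$. The $Z$-component vanishes, as we see by pairing with $\omega$. If $l=0$, then $a$ is a unit vector of $H^1_A$. So in all cases $a$ is gauge equivalent to a nonzero element of $\cH(T_{t_i})$. As in (1), the right hand side divided by $\eta^2$ tends to $Q(a)>0$.
\end{proof}

\subsection{Matching the thresholds}

\begin{Prop}\label{prop:B}
Let $(g,A,\omega)$ be a marked fold of order $n$ and charge $k$, prepared at $N\geq2$ points. There is a metric $g'$, as close as we like to $g$ in $C^\infty$, which carries a marked fold of order $n$ and charge $k+1$, and for which $M_{k+1}(X,g')$ has at least $N-1$ components that are spheres of regular instantons.
\end{Prop}

\begin{proof}
Perform the construction of Section 4.2 for each $i$ separately, with a common $h$ and with parameters $\theta_i,\lambda_i,s_i$. Denote the results by $A_i,\omega_i,\nu_i,\tau_i$. Put $p=(h,\theta_1,\dots,\theta_N)$ and
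\[
\Phi_{\lambda,s}(p)=\bigl((\nu_i,\pi_{s_i}\omega_i)_{1\leq i\leq N},\ j^{2n+4}_{x_0}(\omega_1-\re\varphi_1)\bigr).
\]
Each $\Theta$ has dimension $\dim H^1_A+8$, and $\mathcal V$ has codimension 8 in the target of $j^6$. So the domain and the target of $\Phi$ have the same dimension.

The limit $\Phi_{0,0}$ is smooth and vanishes at $p=0$. Its derivative there is injective. Indeed, if the $\nu_i$ vanish to first order, then $\theta_i=\theta(h)$ and $\omega_i=\omega_h$ to first order, and $\omega_h$ is annihilated by each $T_{t_i}$. The other equations then say that the derivative in Definition \ref{def:prepared}(3) vanishes. Choose a closed ball $\mathbb B$ in which $0$ is the only zero of $\Phi_{0,0}$.

Let $s\to0$ with $\lambda_i^{9/10}\leq s_i$. By Lemmas \ref{lem:extended} and \ref{lem:decay}, any limit of zeros of $\Phi_{\lambda,s}$ is a zero of $\Phi_{0,0}$. So the zeros tend to $0$, and the degree of $\Phi_{\lambda,s}$ on $\mathbb B$ is the same for all small such $(\lambda,s)$. Letting first $\lambda\to0$ and then $s\to0$, we see that it is $\pm1$.

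From now on $s_i=\lambda_i^{9/10}$ and $\lambda_i\leq\lambda_+$, where $\lambda_+$ is so small that Proposition \ref{prop:child} applies at every zero. Put $\Delta_i=\tau(h)-\tau_i$. At every zero we have
\[
c\lambda_i^4\leq\Delta_i\leq\epsilon(\lambda_i),
\]
for a function $\epsilon$ which tends to $0$ with $\lambda_i$. The upper bound holds because $\nu_i=0$ forces $\theta_i-\theta(h)\to0$ as $\lambda_i\to0$. Fix $\lambda_1<\lambda_+$ with $2\epsilon(\lambda_1)<c\lambda_+^4$, and then $\lambda_-<\lambda_1$ with $\epsilon(\lambda_-)<c\lambda_1^4$. For $0<\delta<c\lambda_+^4/2$ consider the equations
\begin{equation}\label{eq:match}
\Phi_{\lambda,s}(p)=0,\qquad\Delta_i-\Delta_1-\delta=0\quad(2\leq i\leq N)
\end{equation}
for $(p,\lambda_2,\dots,\lambda_N)\in\mathbb B\times[\lambda_-,\lambda_+]^{N-1}$. Where $\Phi=0$, the function $\Delta_i-\Delta_1-\delta$ is negative for $\lambda_i=\lambda_-$ and positive for $\lambda_i=\lambda_+$. The linear homotopy from these functions to $\lambda_i-\lambda_1$ therefore creates no zero on the boundary. So \eqref{eq:match} has degree $\pm1$, and it has a solution.

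At a solution, $\tau_i=\tau_1-\delta$ for $i\geq2$. Put $g'=g_{h+\tau_1h_0}$. Then $(g',A_1,\omega_1)$ is a marked fold of order $n$. Let $\delta\to0$ along a sequence for which the solutions converge. In the limit $A_2,\dots,A_N$ are folds for one metric. They are distinct, since their curvatures concentrate at different points, and $\dim H^1\geq8$ for each. For small $\delta$, the instanton $A_i$ lies in the chart of Section 2.3 about the $i$-th limit, and its parameter is $\tau_i<\tau_1$. So $g'$ lies above the threshold of that chart. Lemma \ref{lem:sphere} gives $N-1$ disjoint spheres. Finally $g'\to g$ as $\lambda_+\to0$.
\end{proof}

\section{The Initial Fold}

\begin{Prop}\label{prop:start}
Some closed simply connected 4-manifold carries a marked fold of order $50$.
\end{Prop}

We start from a rigid instanton with a very large obstruction space, and then remove all obstructions but one.

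\subsection{Rigid instantons}
Let $X_d$ be a general complete intersection of three hypersurfaces of degree $6d$ in the weighted projective space $\mathbb P(2,2,2,3,3,3)$. It misses the two singular planes, so it is a smooth surface, with canonical bundle $\cO(18d-15)$. The link of its affine cone is simply connected [Ha] and is a circle bundle over $X_d$. So $X_d$ is simply connected.

The coordinates of weight 2 define a finite map $\pi:X_d\to\mathbb P^2$. The coordinate ring of $X_d$ is free over the ring which they generate, and the degrees of its generators are given by the polynomial $(1+t^3+\dots+t^{6d-3})^3$. Hence $\pi_*\cO$ is a sum of line bundles $\cO(-3j)$ with $j\geq0$. For $d=1$ it is $\cO\oplus\cO(-3)^3$.

Put $\mathcal E=\pi^*T\mathbb P^2\otimes\cO(-3)$. It has trivial determinant. For $i\geq0$ the bundle $\End_0(T\mathbb P^2)(-i)$ has $H^0=0$. It has $H^1=0$ unless $i=1,2$, and $H^2=0$ if $i\leq3$. Therefore
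\[
H^0(\End_0\mathcal E)=H^1(\End_0\mathcal E)=0,\qquad H^2(\End_0\mathcal E)=0\ \text{ if }d=1 .
\]
The pull-back of a stable bundle by a finite map is polystable [HL, Section 3.2]. Since $\mathcal E$ is simple, it is stable. By [D1] it carries an instanton $A$ for each K\"ahler metric in the class $c_1(\cO(1))$. By [DK, Section 6.4], $H^1_A=0$ and $H^2_A$ consists of the real parts of the holomorphic 2-forms with values in $\End_0\mathcal E$.

\begin{Lem}\label{lem:bubble}
There is a bubble of type \emph{(b)}, with simply connected compactification, for which $P$ is not a multiple of an isometry.
\end{Lem}

\begin{proof}
The instanton on $X_1$ is acyclic. Suppose that $F_A:\Lambda^-\to\ad$ is a nonzero multiple of an isometry on an open set. After a conformal change it is an isometry. The Bianchi identity then says that the metric connection induced by $A$ on $\Lambda^-$ is torsion free, so it is the Levi-Civita connection. Its curvature is a multiple of the identity, so $W^-=0$ on this set.

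But $X_1$ has signature $K^2-8\chi(\cO)=9-32<0$, so $W^-$ does not vanish identically. Hence at some point $F_A$ has rank at least 2 and is not a multiple of an isometry. Flatten the metric near this point by a $C^{1,\alpha}$-small change. The acyclic instanton persists, and its curvature changes little.
\end{proof}

\subsection{Prescribing the jet}
Put $J=104$, and let $d_0$ be the dimension of the target of $j^J$. Take $x_0\in X_d$ at which $\pi$ is unramified. The canonical bundle is $\pi^*\cO(9d-9)\otimes\cO(3)$. So for large $d$ the holomorphic 2-forms with values in $\End_0\mathcal E$ have arbitrary holomorphic jets of order $J+d_0+3$ at $x_0$. Fix such a $d$. Choose the K\"ahler metric to be flat near $x_0$ and on another ball $B'$, disjoint from $O$. Choose a marking in holomorphic coordinates at $x_0$.

\begin{Lem}\label{lem:full}
There is a perturbation $h$, vanishing near $x_0$ and on $B'$, such that for small $\varepsilon\neq0$ the instanton $A_{\varepsilon h}$ has the following properties.
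\begin{enumerate}
\item $j^J_{x_0}$ is surjective on $H^2$, and $\cH(\cS_{50})=0$.
\item There is $\omega(\varepsilon)\in H^2$ with $\omega(\varepsilon)-\re\varphi_{\varepsilon h}=O(r^J)$, which converges to a nonzero $\omega(0)\in H^2_A$ as $\varepsilon\to0$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $J\leq M<J+d_0$ choose an element of $H^2_A$ with leading term $\re(z^Mf\,dz\wedge dw)$. Let $W$ be their span. Then $j^J_{x_0}$ vanishes on $W$, and each nonzero $\eta\in W$ has a multiple of one of these leading terms. By Lemmas \ref{lem:jets} and \ref{lem:first}, the derivative of $h\mapsto j^J_{x_0}\eta_h$ is surjective. By compactness, one finite dimensional space of perturbations serves for all $\eta$. For fixed $\eta$ the kernel has codimension $d_0$, while $\mathbb P(W)$ has dimension $d_0-1$. So for a general $h$ the map
\[
\eta\mapsto\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}\,j^J_{x_0}\eta_{\varepsilon h}
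\]
is injective on $W$, and hence bijective.

This proves that $j^J_{x_0}$ is surjective for small $\varepsilon\neq0$. The source of an element of $\cH(\cS_{50})$ annihilates $H^2$. So its part of top order annihilates all closed self-dual polynomials. By Remark \ref{rem:detect} the source is zero. Since $H^1=0$, (1) follows.

Choose $\omega'\in H^2_A$ with $\omega'-\re\varphi=O(r^J)$. After division by $\varepsilon$, the equation $j^J_{x_0}((\omega'+\eta)_{\varepsilon h}-\re\varphi_{\varepsilon h})=0$ has a unique solution $\eta\in W$, which converges as $\varepsilon\to0$. This gives (2).
\end{proof}

\subsection{Removing the other obstructions}
Let $\mathcal P\subset\Lambda^+\otimes\g$ be the $SO(3)\times SO(3)$ orbit given by Lemma \ref{lem:bubble}. Call $(y,P)\in B'\times\mathcal P$ \emph{adapted} to $\omega$ if the function $R\mapsto\ip{\omega(y),RP}$ on the group $SO(3)$ of gluing parameters has a nondegenerate maximum at the identity. In that case $\omega(y)\perp[\g,P]$.

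\begin{Lem}\label{lem:adapted}
If $\eta\in H^2_A$ satisfies $\eta(y)\perp[\g,P]$ for all pairs adapted to $\omega(0)$, then $\eta\in\R\,\omega(0)$.
\end{Lem}

\begin{proof}
Both forms take values in $\Lambda'\otimes\ad$, where $\Lambda'\subset\Lambda^+$ is the plane orthogonal to the K\"ahler form. Let $y\in B'$ be a point where $\omega(0)$ has rank 2. Write the components of $\omega(0)(y)$, $\eta(y)$ and $P$ in an orthonormal basis of $\Lambda'$ as $3\times2$ matrices $v$, $v'$ and $p$.

By Lemma \ref{lem:bubble} we can arrange that $p^Tp$ is positive definite and not scalar. Rotations of $\Lambda'$ move $p^Tp$ around an embedded circle in the projectivized cone of positive matrices. For each point of this circle the maximum over $R$ is nondegenerate. By the polar decomposition it occurs at $p=vS$, with $S$ symmetric and positive definite. The relation $p^Tp=S(v^Tv)S$ is a homeomorphism of the projectivized cone. So the matrices $S$ also form an embedded circle. They cannot lie on a line, and hence they span all symmetric matrices.

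The hypothesis reads $[v_1',p_1]+[v_2',p_2]=0$. It implies that $v'=vN$ for a $2\times2$ matrix $N$, and that $NS$ is symmetric. This holds for all symmetric $S$, so $N$ is scalar. Thus $\eta$ is a function times $\omega(0)$ on an open set. Both forms are closed, so the function is locally constant. Unique continuation finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:start}]
Finitely many pairs $(y_1,P_1),\dots,(y_L,P_L)$ suffice in Lemma \ref{lem:adapted}. After moving them slightly we may assume that the $y_i$ are distinct. Fix a small $\varepsilon\neq0$, and write $A,\omega$ for $A_{\varepsilon h},\omega(\varepsilon)$. Nondegenerate maxima persist, so we can adapt the pairs to $\omega$. It remains true that only the multiples of $\omega$ in $H^2_A$ annihilate all $[\g,P_i]\delta_{y_i}$.

Glue the bubbles at the $y_i$. The manifold is
\[
X=X_d\,\sharp\,X_1\,\sharp\cdots\sharp\,X_1\qquad(L\text{ copies of }X_1).
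\]
We use two sets of parameters. The first consists of the $L$ gluing parameters in $SO(3)$. The second is an element $\eta$ of a subspace of $H^2_A$ on which $j^J_{x_0}$ is bijective. We give $u_\lambda$ the same pairing with $Z$ as $\omega+\eta$. Consider the equations
\[
\nu_\lambda=0,\qquad j^J_{x_0}(\omega_\lambda-\re\varphi_\lambda)=0 .
\]
For $\lambda=0$ they say that $\eta=0$ and that each gluing parameter is critical for $\omega(y_i)$. This solution is nondegenerate. By Lemma \ref{lem:extended} and degree theory there are solutions for small $\lambda>0$ which converge to it. For these, $H^2_{A_\lambda}=\R\omega_\lambda$ by Lemma \ref{lem:limits}(ii).

It remains to prove that $Q$ is positive definite on $\cH(\cS_{50})$ for small $\lambda$. Let $\omega_Y$ be the limit of $\omega_\lambda$ on the $i$-th bubble. Let $\kappa=d_Iu\in K$, with $u\to\xi$ at infinity. The tail of $\kappa$ is $[a_{P_i\delta_0},\xi]$ plus an exact form. So Stokes' theorem gives
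\[
\frac12\int_Y\ip{\omega_Y\wedge[\kappa\wedge\kappa]}
=\frac12\lim_{R\to\infty}\int_{r=R}\ip{\omega_Y\wedge[u,d_Iu]}
=-\frac12\ip{\omega(y_i),[\xi,[\xi,P_i]]} .
\]
This is positive definite in $\xi$, because the pair is adapted.

Suppose $Q(a_\lambda)\leq0$ for a sequence $\lambda\to0$, with $a_\lambda\in\cH(\cS_{50})$ normalized as in Proposition \ref{prop:child}. Near $y_i$ write $a_\lambda=\kappa_i^\lambda+a'$ as in Lemma \ref{lem:limits}(i). Then $|\kappa_i^\lambda|\leq C|\kappa_i|\rho^{-3}$ and $|a'|\leq C\rho^{-3/2}$. The contribution to $Q$ from outside the sets $N_\lambda$ is bounded. Hence
\[
0\geq Q(a_\lambda)\geq\sum_i\bigl(c\lambda^{-2}|\kappa_i|^2-C\lambda^{-1/2}|\kappa_i|\bigr)-C ,
\]
and all $\kappa_i$ tend to zero. So $a_\lambda$ converges to a nonzero element of the space $\cH(\cS_{50})$ of $A$. This contradicts Lemma \ref{lem:full}(1).
\end{proof}

\section{The Moduli Spaces}

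\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X$ and a marked fold of order 50 be given by Proposition \ref{prop:start}. Let $k_0$ be its charge and $g_0$ its metric. We construct smooth metrics $g_j$ with the following properties.
\begin{enumerate}
\item $g_j$ carries a marked fold of order $50+j$ and charge $k_0+j$.
\item For $j\geq1$, $M_{k_0+j}(X,g_j)$ has $N_{k_0+j}$ components which are spheres of regular instantons. They persist for all metrics within some $C^3$ distance $\varepsilon_j>0$ of $g_j$.
\item $\norm{g_{j+1}-g_j}_{C^{50+j}}<2^{-j-2}\min(\varepsilon_0,\dots,\varepsilon_j)$.
\end{enumerate}
The norms are taken with respect to $g_0$, and $\varepsilon_0=1/2$. Given $g_j$, apply Proposition \ref{prop:A} with $N=N_{k_0+j+1}+1$, and then Proposition \ref{prop:B}. The result is $g_{j+1}$.

By (3), the sequence converges in $C^\infty$ to a metric $g$, which is within $\varepsilon_j$ of $g_j$ for every $j$. By (2), $M_k(X,g)$ has at least $N_k$ components of the required kind for every $k>k_0$.
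\end{proof}

\begin{Rem}
Any finite number of the spheres survive a small change of $g$. So for each $k_1$ there is a nonempty open set of metrics on $X$ for which the conclusion holds for $k_0<k\leq k_1$. This set contains metrics for which all instantons are regular. For all $k$ at once, our metric is special. The argument does not decide whether the Atiyah--Jones conjecture holds for a residual set of metrics, or for real analytic metrics.
\end{Rem}

\end{document}
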